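\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{MainTheorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbf U}
\newcommand{\B}{\mathcal B}
\newcommand{\La}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Extremal weight modules of quantum Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

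\begin{abstract}
Let $\g$ be a symmetrizable Kac--Moody algebra and $V(\lambda)$ Kashiwara's extremal weight module. For affine $\g$, Nakajima and Beck--Nakajima described $V(\lambda)$ by tensor products and Schur functions, and showed that its global base is almost orthonormal. Kashiwara conjectured that the last property holds for every $\g$. We show that the conjecture is false in every indefinite type, and we prove a corrected form for all $\g$ and all $\lambda$: the radical of the bilinear form is spanned by a part of the global base, and the rest of the base is almost orthonormal. We also construct analogues of the Schur function operators on the quotient by the radical, and determine when the map to a tensor power preserves crystal lattices.
\end{abstract}
\maketitle

\section{Introduction}

Kashiwara \cite{K94} attached to each integral weight $\lambda$ of a symmetrizable Kac--Moody algebra $\g$ a module $V(\lambda)$, generated by an extremal vector $u_\lambda$. It has a crystal base $(\La(\lambda),\B(\lambda))$ and a global base $\{G(b)\}$. If $\lambda$ or $-\lambda$ lies in the Tits cone, it is a highest or lowest weight module. This paper is about the other weights.

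Let us recall the affine case. For level zero weights in untwisted type $ADE$, Nakajima \cite[Theorems 1 and 3]{N} proved the following.
\begin{itemize}
\item[(a)] $V(\lambda)$ embeds in a tensor product of fundamental modules, and the embedding preserves crystal lattices.
\item[(b)] Schur functions act on $V(\lambda)$. Applied to the $G(b)$ with $b$ in the connected component $\B_0(\lambda)$ of $u_\lambda$, they give the global base.
\item[(c)] The global base is almost orthonormal.
\end{itemize}
Statements (a) and (b) had been conjectured in \cite{K02}; see also \cite{Be}. Beck--Nakajima \cite{BN} extended all three to every affine type. Kashiwara then conjectured that (c) holds for every symmetrizable $\g$ \cite[end of \S2]{K05}.

We study these statements with no restriction on $\g$ or $\lambda$. The form in (c) is characterized by
\[
 (u_\lambda,G(b))=\delta_{b,u_\lambda},\qquad (xu,v)=(u,\psi(x)v)
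\]
(see \S2 for the notation). Let $R(\lambda)$ be its radical, and put
\[
 V^\circ(\lambda)=V(\lambda)/R(\lambda),\qquad
 D(\xi)=\tfrac12\bigl((\lambda,\lambda)-(\xi,\xi)\bigr).
\]

\begin{MainTheorem}\label{thm1}
Let $\g$ be any symmetrizable Kac--Moody algebra and $\lambda$ any integral weight. There is a union $\B^\circ(\lambda)$ of connected components of $\B(\lambda)$, containing $u_\lambda$, with the following properties.

\textup{(1)} $R(\lambda)$ is spanned by the $G(b)$ with $b\notin\B^\circ(\lambda)$. It is the largest proper submodule spanned by global base elements. In particular $V^\circ(\lambda)$ has a crystal base $(\La^\circ(\lambda),\B^\circ(\lambda))$ and a global base.

\textup{(2)} If $b,b'\in\B^\circ(\lambda)$ have weight $\xi$, then $D(\xi)\ge0$ and
\[
 (G(b),G(b'))\in\delta_{bb'}+q\Z[q].
\]
The coefficients of this polynomial are symmetric about degree $D(\xi)$. They are nonnegative if $\g$ is symmetric.

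\textup{(3)} $\La^\circ(\lambda)=\{v\in V^\circ(\lambda)\mid (v,v)\text{ is regular at }q=0\}$. The vectors $\pm G(b)$, $b\in\B^\circ(\lambda)$, are exactly the bar-invariant $v$ in the integral form of $V^\circ(\lambda)$ with $(v,v)\in1+q\Z[q]$.
\end{MainTheorem}

The next theorem supplies the operators in (b).

\begin{MainTheorem}\label{thm2}
Let $\g$ be as above and suppose $(\mu,\mu)=(\lambda,\lambda)$.

\textup{(1)} For each $z\in\B^\circ(\lambda)$ of weight $\mu$ there is a homomorphism $\Phi_z\colon V^\circ(\mu)\to V^\circ(\lambda)$ sending $u_\mu$ to $G(z)$. These maps form a basis of $\Hom(V^\circ(\mu),V^\circ(\lambda))$.

\textup{(2)} $\Phi_z(\La^\circ(\mu))\subset\La^\circ(\lambda)$. More precisely, the matrix of $\Phi_z$ in the global bases has entries in $\Z$, and in $\Z_{\ge0}$ if $\g$ is symmetric.

\textup{(3)} The induced map $\Phi_z^0$ at $q=0$ sends $\B_0(\mu)$ onto the connected component of $z$, and $\Phi_z(G(b))=G(\Phi_z^0b)$ for $b\in\B_0(\mu)$.
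\end{MainTheorem}

For affine $\g$ we have $R(\lambda)=0$ by \cite{N,BN}. In the situation of \cite{N}, the $\Phi_z$ with $\mu\in\lambda+\Z\delta$ are the multiplications by Schur functions. In indefinite type the passage to $V^\circ(\lambda)$ cannot be avoided, and (a) has no literal extension:

\begin{MainTheorem}\label{thm3}
Let $\g$ be indecomposable of indefinite type, and let $m\ge2$. The following are equivalent.

\textup{(1)} $\lambda$ or $-\lambda$ lies in the Tits cone.

\textup{(2)} $R(m\lambda)=0$.

\textup{(3)} The homomorphism $V(m\lambda)\to V(\lambda)^{\otimes m}$, $u_{m\lambda}\mapsto u_\lambda^{\otimes m}$, sends $\La(m\lambda)$ into $\La(\lambda)^{\otimes m}$.
\end{MainTheorem}

Together with \cite{BN}, this shows that Kashiwara's conjecture holds for an indecomposable $\g$ if and only if $\g$ is of finite or affine type.

In rank two hyperbolic type, Sagaki--Yu \cite{SY} proved that $V(\Lambda_1-\Lambda_2)$ is irreducible, and Hiasa \cite{H} gave polyhedral realizations of $\B(\lambda)$. The closest general result is due to Lee \cite{Lee}. He categorifies $V(\lambda)$ for all symmetrizable $\g$, using bases of indecomposable objects in place of global bases, and obtains a symmetric bilinear form on it. We do not use his results.

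The proofs in \cite{N,BN} rest on imaginary root vectors. We use instead the smallest nonzero quotient of a principal $2$-representation, which is the idea behind the cell $2$-representations of Mazorchuk--Miemietz \cite{MM}. The link between almost orthonormality and nonnegative gradings is developed in \cite{W15}. Exhausting a module by Demazure modules, in order to apply results on one half of the quantum group, is also the method of Fang--He \cite{FH}. Our use of the hard Lefschetz theorem in \S4 is modelled on \cite{EW}.

\section{Preliminaries}

\subsection{Quantized enveloping algebra}

Let $P$ be the weight lattice, $Q$ the root lattice and $W$ the Weyl group. The simple roots $\alpha_i$ ($i\in I$) are linearly independent, and so are the simple coroots $h_i$. We normalize the invariant form so that $d_i=(\alpha_i,\alpha_i)/2$ is a positive integer, with all $d_i=1$ if $\g$ is symmetric.

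Let $\U$ be the quantized enveloping algebra over $\Q(q)$, with generators $e_i,f_i,q^h$. Put $q_i=q^{d_i}$ and $t_i=q^{d_ih_i}$. The coproduct is
\[
 \Delta e_i=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad
 \Delta f_i=f_i\otimes1+t_i\otimes f_i .
\]
The anti-involutions $\psi$ and $\dagger$ fix $q^h$ and satisfy
\[
 \psi(e_i)=q_i^{-1}t_i^{-1}f_i,\qquad \psi(f_i)=q_i^{-1}t_ie_i,\qquad e_i^\dagger=f_i .
\]
If $x\in\U$ has weight $\xi-\mu$ and $v$ is a vector of weight $\xi$, then
\begin{equation}\label{psi}
 \psi(x)v=q^{D(\xi)-D(\mu)}x^\dagger v .
\end{equation}
We write $\{G(c)\mid c\in\B(-\infty)\}$ for the global base of $\U^+$, and $\widetilde\U=\bigoplus_\lambda\U a_\lambda$ for the modified algebra.

\subsection{Extremal vectors}\label{ss:ext}

A vector $u$ of weight $\lambda$ in an integrable module is extremal if there are vectors $S_wu$ ($w\in W$), with $S_1u=u$, satisfying the following condition. Put $m=\langle h_i,w\lambda\rangle$. If $m\ge0$, then $e_iS_wu=0$ and $f_i^{(m)}S_wu=S_{s_iw}u$. If $m\le0$, then $f_iS_wu=0$ and $e_i^{(-m)}S_wu=S_{s_iw}u$.

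The module $V(\lambda)$ is universal for this property. The projection $\U a_\lambda\to V(\lambda)$ respects global bases, and so does the isomorphism $V(w\lambda)\to V(\lambda)$, $u_{w\lambda}\mapsto S_wu_\lambda$ \cite[\S8]{K94}. Hence, for fixed $w$, the nonzero vectors $G(c)S_wu_\lambda$ are distinct global base elements.

Fix a periodic sequence $i_1,i_2,\dots$ containing every element of $I$. Define
\[
 v_0=u_\lambda,\qquad m_k=\max(0,\langle h_{i_k},\wt v_{k-1}\rangle),\qquad
 v_k=f_{i_k}^{(m_k)}v_{k-1}.
\]

\begin{Lemma}\label{chain}
Let $b\in\B(\lambda)$. For all large $k$ there is a unique $c\in\B(-\infty)$ with $G(b)=G(c)v_k$.
\end{Lemma}

\begin{proof}
We have $v_{k-1}=e_{i_k}^{(m_k)}v_k$ and $f_{i_k}v_k=0$. So the spaces $\U^+v_k$ increase, and the $k$-th one is stable under $f_{i_k}$. Their union is therefore a submodule containing $u_\lambda$.
\end{proof}

\subsection{A bilinear form}

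\begin{Lemma}\label{form}
There is a unique bilinear form on $V(\lambda)$ with $(u_\lambda,G(b))=\delta_{b,u_\lambda}$ and $(xu,v)=(u,\psi(x)v)$. It is symmetric. For $b,b'$ of weight $\xi$, the element $q^{-D(\xi)}(G(b),G(b'))$ lies in $\Z[q^{\pm1}]$ and is bar-invariant. Moreover $(v_k,G(b))=\delta_{b,v_k}$.
\end{Lemma}

\begin{proof}
Let $\tau(v)$ be the coefficient of $u_\lambda$ in $v$ with respect to the global base. The map $\dagger$ fixes $a_\lambda$ and permutes the global base of $\widetilde\U$ up to sign \cite[26.3.2]{Lu}. Hence $\tau(\psi(x)yu_\lambda)$ is symmetric in $x$ and $y$. It depends only on $yu_\lambda$, so also only on $xu_\lambda$, and it defines the form. Uniqueness is clear. Integrality and bar invariance follow from \eqref{psi}.

For the last claim use induction on $k$. With $i=i_k$ and $m=m_k>0$ we have $(v_k,G(b))=(v_{k-1},e_i^{(m)}G(b))$. By \cite[\S5.3]{K93},
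\[
 e_i^{(m)}G(b)=\begin{bmatrix}\varphi_i(b)+m\\ m\end{bmatrix}_{q_i}G(\tilde e_i^{\,m}b)
 +\bigl(\text{terms with }\varphi_i>\varphi_i(b)+m\bigr).
\]
Since $\varphi_i(v_{k-1})=m$, the vector $v_{k-1}$ occurs only for $b=v_k$, and then with coefficient $1$.
\end{proof}

By \eqref{psi}, the form in \cite{K05} differs from this one by a power of $q$ on each weight space.

\subsection{The Kac--Moody $2$-category}

By \cite[14.1.2]{Lu} there is a finite graph with an automorphism $\sigma$ whose set of vertex orbits is $I$. The orbit $i$ consists of $d_i$ pairwise non-adjacent vertices, and distinct orbits $i,j$ are joined by $-(\alpha_i,\alpha_j)$ edges. If $\g$ is symmetric, then $\sigma=1$. We denote vertices by $a,a'$.

Let $\tilde\g$ be the symmetric Kac--Moody algebra of the graph, with root lattice $\widetilde Q$. Lift $\lambda$ by $\langle h_a,\lambda\rangle=\langle h_i,\lambda\rangle$ for $a\in i$, and lift $\alpha_i$ to $\sum_{a\in i}\alpha_a$. This identifies $\lambda+Q$ with the $\sigma$-fixed part of $\lambda+\widetilde Q$. The formula $D(\lambda+\beta)=-(\lambda,\beta)-(\beta,\beta)/2$ extends $D$ to $\lambda+\widetilde Q$. We call $\xi$ a \emph{top weight} if $D(\xi)=0$. Simple reflections preserve $D$.

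Let $\cU$ be the idempotent completed graded $2$-category of $\tilde\g$ over $\C$ \cite{KL,R08,Br}, with object set $\lambda+\widetilde Q$. We take the quiver Hecke polynomials attached to a $\sigma$-stable orientation, so $\sigma$ acts on $\cU$ by relabelling. The symbol $\Hom$ denotes the sum over all degrees, and isomorphisms have degree $0$. The shift is normalized by $\dim_q\Hom(Y,qZ)=q\dim_q\Hom(Y,Z)$.

In Rouquier's presentation, the $E_a$ carry dots and crossings satisfying the quiver Hecke relations, and $F_a$ is right adjoint to $E_a$ up to shift. The mate $E_{a'}F_a\to F_aE_{a'}$ of a crossing is invertible for $a\ne a'$. For $m=\langle h_a,\xi\rangle$, the mates of the crossing and of the powers $0,\dots,|m|-1$ of the dot give an isomorphism
\begin{equation}\label{inv}
\begin{aligned}
 E_aF_a1_\xi&\to F_aE_a1_\xi\oplus[m]1_\xi&&\text{if }m\ge0,\\
 E_aF_a1_\xi\oplus[-m]1_\xi&\to F_aE_a1_\xi&&\text{if }m\le0.
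\end{aligned}
\end{equation}
We use the following known results.

\smallskip\noindent
\textbf{(K1)} \cite{KL,W16}. The $\Hom$ spaces are bounded below and finite dimensional in each degree. The Krull--Schmidt property holds, and the split Grothendieck group is the modified integral form for $\tilde\g$. The algebra $\End(1_\xi)$ is nonnegatively graded, with degree zero part $\C$.

\smallskip\noindent
\textbf{(K2)} \cite{Br}. Every $1$-morphism $A$ has a left adjoint $A^L$ and a right adjoint $A^R$. Let $A\colon\mu\to\xi$ be a word in the generators or their divided powers, and let $A^\dagger$ be the reversed word with $E$ and $F$ exchanged. In any $2$-representation,
\begin{align*}
 \Hom(AY,Z)&\cong q^{D(\xi)-D(\mu)}\Hom(Y,A^\dagger Z),\\
 \Hom(Z,AY)&\cong q^{D(\xi)-D(\mu)}\Hom(A^\dagger Z,Y).
\end{align*}

\noindent
\textbf{(K3)} Let $\cP$ be the set of self-dual indecomposable projective quiver Hecke modules, regarded as summands of words in the $E_a$. Under the monoidal equivalence of \cite{VV} and \cite[Theorem 5.7]{R12}, they are Lusztig's simple perverse sheaves, and their classes form the canonical base. The space $\Hom(P1_\xi,P'1_\xi)$ is spanned over $\End(1_\xi)$ by quiver Hecke morphisms \cite[\S3.2]{KL}. Hence it is nonnegatively graded, and its degree zero part is $\C\,\mathrm{id}$ if $P=P'$ and $0$ otherwise. Likewise $\End(F_a1_\xi)$ is nonnegatively graded.

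\smallskip\noindent
\textbf{(K4)} Each $P'\in\cP$ has an endomorphism $\ell$ of degree $2$ with the following property. If $P,P''\in\cP$ and $q^nP''$ is a summand of $PP'$, then $\mathrm{id}_{P''}$ factors through $(P\ell)^{|n|}$.

This is the relative hard Lefschetz theorem \cite[6.2.10]{BBD}. Indeed, $PP'$ is the direct image of a simple perverse sheaf under the projective map that forgets a subrepresentation. Take for $\ell$ the equivariant first Chern class of the determinant character. Then $P\ell$ is, up to sign, the class of a relatively ample line bundle.

\subsection{Folding}

An \emph{equivariant} object or $1$-morphism is a pair $(Y,\phi)$ with an isomorphism $\phi\colon\sigma Y\to Y$. Then $\sigma$ acts on the $\Hom$ space between two of them. Adjoints of equivariant $1$-morphisms are given the mate structure, for which units and counits are equivariant.

For $i\in I$ put $\bE_i=\prod_{a\in i}E_a$. Crossings identify the different orderings of this product, so $\bE_i$ is equivariant. So is $\bF_i=\bE_i^\dagger$, as a shift of its right adjoint.

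Lusztig's twisted Grothendieck group \cite[Chapter 11]{Lu} is generated by equivariant objects, subject to three kinds of relations. Classes are additive. Multiplying $\phi$ by a root of unity multiplies the class by that root. An object has class zero if $\phi$ permutes two or more summands, whose sum is the whole object, cyclically. Traces of $\sigma$ on $\Hom$ spaces respect these relations.

\smallskip\noindent
\textbf{(K5)} In the twisted Grothendieck ring of the category generated by $\cP$, the assignment $e_i\mapsto\bE_i$ defines an embedding of $\U^+$. Each $G(c)$ is the class of an equivariant structure on some $P_c\in\cP$, and $c\mapsto P_c$ is injective. For $G(c)=e_i^{(m)}$ we have $P_c=\bE_i^{(m)}:=\prod_{a\in i}E_a^{(m)}$.

This is Lusztig's construction of the canonical base \cite[Chapters 12--14]{Lu}, read through the equivalence in (K3). It is treated in terms of quiver Hecke algebras in \cite{McN,MSZ}.

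\section{A study of the radical}

\subsection{Full objects}

Let $\mu$ be a $\sigma$-fixed top weight. Let $\mathcal C$ be a quotient of $\cU1_\mu$ by a graded ideal that is stable under left composition with $1$-morphisms. It is a Krull--Schmidt $2$-representation.

We call an object $Y$ of $\mathcal C$ \emph{full} if $\End(Y)=\C$ and the map
\[
 \Hom_\cU(A,B)\to\Hom_{\mathcal C}(AY,BY)
\]
is surjective for all $1$-morphisms $A,B$. By adjunction it suffices to check this when $A$ is an identity.

\begin{Lemma}\label{transport}
Let $Y$ be full of weight $\xi$. Suppose $m=\langle h_a,\xi\rangle>0$ and $E_aY=0$. Then $Y'=F_a^{(m)}Y$ is full, and $E_a^{(m)}Y'\cong Y$.
\end{Lemma}

\begin{proof}
Write $E=E_a^{(m)}$ and $F=F_a^{(m)}$. Between the weights $\xi$ and $s_a\xi$ they are biadjoint without shift. The $\mathfrak{sl}_2$ relations in the Grothendieck group give $EFY\cong Y$ and $E_a^{(m+1)}F_a^{(m+1)}Y=0$. By adjunction, $\End(Y')=\C$ and $F_aY'=0$.

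The same relations give $FE1_{s_a\xi}\cong1_{s_a\xi}\oplus C$, where $C$ is a sum of shifts of $E_a^{(k)}F_a^{(k)}$ with $k>0$. Thus $CY'=0$, and the projection $p\colon FE\to1$ is an isomorphism on $Y'$.

Let $\eta\colon1\to FE$ and $\epsilon\colon EF\to1$ be the unit and counit. Since $Y$ is full, any morphism $Y'\to BY'$ has the form $\theta Y$ with $\theta\colon F\to BF$. Put $\theta'=(\theta E)\circ\eta$, so that $\theta=(BF\epsilon)\circ(\theta'F)$. As $\End(Y')=\C$, we have $F\epsilon Y=t\cdot pY'$ for a scalar $t$. Hence $\theta Y=t\,(Bp\circ\theta')Y'$, as required.
\end{proof}

Let $Y$ be the image of $1_\mu$ in $\mathcal C$. Take the numbers $m_k$ of \S\ref{ss:ext} for $V(\mu)$, and put
\begin{equation}\label{Ak}
 A_k=(\bE_{i_k}^{(m_k)})^R\cdots(\bE_{i_1}^{(m_1)})^R1_\mu,\qquad Y_k=A_kY .
\end{equation}
Here $(\bE_i^{(m)})^R\cong\prod_{a\in i}F_a^{(m)}$, because all the weights involved are top.

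\begin{Proposition}\label{mixed}
Assume that $Y$ is full. Assume also that every full object $Y'$ of top weight $\xi$ satisfies
\begin{equation}\label{star}
 E_aY'=0\ \text{ if }\langle h_a,\xi\rangle\ge0,\qquad
 F_aY'=0\ \text{ if }\langle h_a,\xi\rangle\le0 .
\end{equation}

\textup{(1)} Each $Y_k$ is full, and $Y_{k-1}\cong\bE_{i_k}^{(m_k)}Y_k$.

\textup{(2)} For $P,P'\in\cP$, the space $\Hom(PY_k,P'Y_k)$ is nonnegatively graded. Its degree zero part is spanned by the identity if $P=P'$, and vanishes otherwise. In particular $PY_k$ is zero or indecomposable.

\textup{(3)} Every object is, for all large $k$, a direct sum of shifts of objects $PY_k$ with $P\in\cP$.
\end{Proposition}

\begin{proof}
For (1), apply Lemma \ref{transport} to the vertices of each orbit in turn. Then (2) follows from (K3).

Let $H_k$ be the $\Q(q)$-span of the classes of the $PY_k$ in the split Grothendieck group. It is the space generated from the class of $Y_k$ by the $e_a$. By (1) the $H_k$ increase. By \eqref{star} we have $F_aY_k=0$ for $a\in i_k$, so $H_k$ is stable under these $f_a$. Hence $\bigcup_kH_k$ is a submodule containing the class of $Y$. By (K1) it is the whole Grothendieck group over $\Q(q)$. Now (3) follows from (2) and the Krull--Schmidt property.
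\end{proof}

\subsection{The minimal quotient}

Let $\varepsilon\colon\End(1_\lambda)\to\C$ be the projection to degree zero. Call $\theta\colon A\to B$ in $\cU1_\lambda$ \emph{negligible} if
\[
 \varepsilon(\beta\circ C\theta\circ\alpha)=0
\]
for all $1$-morphisms $C$ and all $\alpha\colon1_\lambda\to CA$, $\beta\colon CB\to1_\lambda$. Negligible morphisms form a graded ideal, stable under $\sigma$ and under left composition. Let $\cM=\cM(\lambda)$ be the quotient, and let $X$ be the image of $1_\lambda$.

\begin{Lemma}\label{CY}
The object $X$ is full. For objects $Z,Z'$ of $\cM$ of weight $\xi$, the space $\Hom(Z,Z')$ is finite dimensional, and
\[
 \dim_q\Hom(Z,Z')=q^{2D(\xi)}\dim_{q^{-1}}\Hom(Z',Z).
\]
\end{Lemma}

\begin{proof}
For $\theta\colon1_\lambda\to B$ and $\alpha\colon1_\lambda\to C$, the interchange law gives $C\theta\circ\alpha=\alpha B\circ\theta$. Hence $\theta$ is negligible if and only if $\varepsilon(\beta\theta)=0$ for all $\beta\colon B\to1_\lambda$. The same holds for morphisms $B\to1_\lambda$. Therefore $\End(X)=\C$, so $X$ is full, and the composition
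\[
 \Hom(BX,X)\times\Hom(X,BX)\to\C
\]
is a perfect graded pairing. Both spaces are bounded below, so both are finite dimensional. This proves the lemma for $Z=X$.

By (K2) it follows for $Z=AX$ with $A$ a word. Every object is a summand of a sum of shifts of these, which gives finite dimensionality. Both sides of the formula are additive in $Z$ and are multiplied by $q^{-1}$ when $Z$ is replaced by $qZ$. Since words span the Grothendieck group over $\Q(q)$, the formula holds for all $Z$.
\end{proof}

Let $Y'$ be a full object of $\cM$ of top weight $\xi$, with $\langle h_a,\xi\rangle\ge0$. By (K3), $\End(E_aY')$ is nonnegatively graded. By Lemma \ref{CY}, its graded dimension is symmetric about
\[
 D(\xi+\alpha_a)=-\langle h_a,\xi\rangle-1<0 .
\]
So $E_aY'=0$. The same argument applies to $F_a$. Thus \eqref{star} holds, and Proposition \ref{mixed} applies to $\cM$ and the objects $X_k=A_kX$. Combining it with Lemma \ref{CY}, we obtain
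\begin{equation}\label{range}
 \Hom(PX_k,P'X_k)\text{ lies in degrees }0,\dots,2D(\xi),
\end{equation}
where $\xi$ is the weight of these objects. In particular, $\cM$ has no nonzero object of weight $\xi$ when $D(\xi)<0$.

\subsection{The action of $\U$}

For equivariant objects $Y,Z$ of $\cM$ put
\[
 \langle Y,Z\rangle=\sum_nq^n\operatorname{tr}\bigl(\sigma\mid\Hom(Y,Z)_n\bigr).
\]
Let $[Z]$ be the function $\langle\,\cdot\,,Z\rangle$. Let $K$ be the $\C(q)$-span of these functions, graded by weight. We write $\langle Y,v\rangle$ for the value of $v\in K$ at $Y$.

An equivariant $1$-morphism $A$ acts on $K$ by $[Z]\mapsto[AZ]$. This is well defined because $\langle Y,AZ\rangle=\langle A^LY,Z\rangle$.

\begin{Proposition}\label{action}
The operators $\bE_i,\bF_i$ make $K$ into a $\U$-module. For $c\in\B(-\infty)$,
\begin{equation}\label{adj}
 [P_cZ]=G(c)[Z],\qquad \langle P_cY,v\rangle=\langle Y,\psi(G(c))v\rangle .
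\end{equation}
\end{Proposition}

\begin{proof}
By (K5), the $\bE_i$ define an action of $\U^+$ and the first formula holds. By (K2) and \eqref{psi}, we have $\langle\bE_iY,v\rangle=\langle Y,\psi(e_i)v\rangle$. The pairing is semilinear in its first variable for $q\mapsto q^{-1}$, while the Serre relations and the $G(c)$ are bar-invariant. This gives the Serre relations for the $\bF_i$ and the second formula. It remains to check the commutators.

Let $i\ne j$. The crossing of blocks $\bE_i\bE_j\to\bE_j\bE_i$ is equivariant, since the braid relation holds exactly on three distinct labels. Its mate $\bE_j\bF_i\to\bF_i\bE_j$ is therefore equivariant. It is a composite of invertible mates of single crossings, so $[e_j,f_i]=0$ on $K$.

Now let $i=j$ and $m=\langle h_i,\xi\rangle\ge0$. For a map $s\colon i\to\{0,\dots,m-1,\infty\}$, put $S=s^{-1}(\infty)$, $E_S=\prod_{a\in S}E_a$ and $F_S=E_S^\dagger$. Consider the endomorphism of $E_S\bE_i$ that exchanges the two strands labelled $a$ for each $a\in S$, and places $s(a)$ dots on the strand labelled $a$ for each $a\notin S$. Let
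\[
 \rho_s\colon\bE_i\bF_i1_\xi\to F_SE_S1_\xi
\]
be its mate. The vertices of $i$ are non-adjacent. So crossings of distinct labels square to the identity, commute with dots, and satisfy all braid relations. Hence $\rho_s$ is independent of the chosen orderings, and $\sigma$ carries $\rho_s$ to $\rho_{s\sigma^{-1}}$.

With the appropriate shifts, $\bigoplus_s\rho_s$ is an isomorphism. To see this, apply \eqref{inv} to the innermost pair $E_aF_a$ of $\bE_i\bF_i$. On the summand containing $F_aE_a$, move $F_a$ to the left and $E_a$ to the right by invertible mates of crossings. Repeat with the next pair. The components of the resulting isomorphism are the $\rho_s$.

The summands with nonconstant $s$ are permuted by $\sigma$ without fixed points, so they contribute no trace. The constant maps give $\bF_i\bE_i$ and the shifts $q_i^{m-1-2k}1_\xi$ for $0\le k<m$, each with its standard equivariant structure. Hence $[e_i,f_i]=[m]_{q_i}$ on $K_\xi$.

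For $m\le0$, the mates of the same diagrams give an isomorphism $\bigoplus_sE_SF_S1_\xi\to\bF_i\bE_i1_\xi$ by the second line of \eqref{inv}, and the argument is the same.
\end{proof}

All weights $\xi$ of $K$ satisfy $D(\xi)\ge0$. Hence $K$ is integrable and every vector of top weight is extremal. We obtain a homomorphism
\[
 \pi\colon V(\lambda)\to K,\qquad u_\lambda\mapsto[X].
\]
By \eqref{adj}, $(\bE_i^{(m)})^R$ acts as $f_i^{(m)}$ between top weights. So $\pi(v_k)=[X_k]$.

\begin{Proposition}\label{compare}
For all $c,k$ and all $v\in V(\lambda)$, we have $(G(c)v_k,v)=\langle P_cX_k,\pi(v)\rangle$.
\end{Proposition}

\begin{proof}
By \eqref{adj} it is enough to prove $(v_k,v)=\langle X_k,\pi(v)\rangle$. By Lemma \ref{form}, we must show that $\langle X_k,\pi(G(b))\rangle=\delta_{b,v_k}$ for $b$ of the same weight as $v_k$. For $b=v_k$ this holds because $\End(X_k)=\C$.

Let $b\ne v_k$. Choose $l$ so large that $v_k=G(c_0)v_l$ and $G(b)=G(c_1)v_l$, and that the indecomposable object $X_k$ is a shift of some $PX_l$. Then $c_0\ne c_1$. The weight is top, so by \eqref{range} and Proposition \ref{mixed}(2) we have $\Hom(PX_l,P'X_l)=0$ for $P'\ne P$. Since
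\[
 \langle X_k,P_{c_0}X_l\rangle=\langle X_k,\pi(v_k)\rangle=1,
\]
we must have $P=P_{c_0}$. Hence $\Hom(X_k,P_{c_1}X_l)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Given $b,b'\in\B(\lambda)$, write $G(b)=G(c)v_k$ and $G(b')=G(c')v_k$ by Lemma \ref{chain}. Proposition \ref{compare} gives
\begin{equation}\label{key}
 (G(b),G(b'))=\langle P_cX_k,P_{c'}X_k\rangle .
\end{equation}
There are two cases. If $P_cX_k=0$, then $G(b)\in R(\lambda)$ and $\pi(G(b))=0$. If $P_cX_k\ne0$, then the degree zero part of its endomorphism algebra is $\C\,\mathrm{id}$, on which $\sigma$ acts trivially. So $(G(b),G(b))\in1+q\C[q]$. In particular, which case occurs does not depend on $k$. Define $\B^\circ(\lambda)$ to be the set of $b$ in the second case. It contains $u_\lambda$.

If $b\ne b'$, then $P_c\ne P_{c'}$, and \eqref{key} lies in $q\C[q]$. Integrality and symmetry of the coefficients come from Lemma \ref{form}. If $\sigma=1$, the coefficients are dimensions. This proves (2).

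Let $v=\sum_{b\in\B^\circ(\lambda)}x_bG(b)$ be nonzero, and let $n$ be the least order of the $x_b$ at $q=0$. By (2),
\begin{equation}\label{squares}
 q^{-2n}(v,v)\big|_{q=0}=\sum_b\bigl(q^{-n}x_b\big|_{q=0}\bigr)^2>0 .
\end{equation}
Hence $R(\lambda)$ is spanned by the remaining $G(b)$. It equals $\ker\pi$, by Proposition \ref{compare}. Being a submodule, it is stable under the Kashiwara operators, so $\B^\circ(\lambda)$ is a union of components.

A proper submodule spanned by global base elements omits $u_\lambda$. It is thus orthogonal to $u_\lambda$, and so to $\U u_\lambda$. This completes (1).

Finally, \eqref{squares} gives the description of $\La^\circ(\lambda)$. If $v$ is integral and bar-invariant with $(v,v)\in1+q\Z[q]$, then \eqref{squares} forces $x_b\in\Z$ and $\sum x_b^2=1$. This proves (3).
\end{proof}

\section{Analogues of Schur functions}

We identify $V^\circ(\lambda)$ with its image in $K$. Call an object of $\cM$ \emph{pure} if, for all large $k$, it is a direct sum of objects $PX_k$ ($P\in\cP$) without shifts.

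\begin{Lemma}\label{pure}
Let $P\in\cP$.

\textup{(1)} $PX_k$ is pure for every $k$.

\textup{(2)} If $Z$ is pure of top weight, then $PZ$ is pure.

\textup{(3)} If in addition $P^RZ$ has top weight, then $P^RZ$ is pure.
\end{Lemma}

\begin{proof}
Suppose that $P'X_k$ has top weight. By \eqref{range}, the degree two endomorphism $\ell$ of (K4) vanishes on it. Hence every summand $q^nP''$ of $PP'$ with $n\ne0$ satisfies $P''X_k=0$. So $PP'X_k$ is a sum of objects $P''X_k$ without shifts. This proves (2).

Taking $P'=\bE_{i_k}^{(m_k)}$ expresses $PX_{k-1}$ as such a sum. Iterating gives (1).

For (3), write $P^RZ\cong\bigoplus_jq^{n_j}P_jX_k$ with nonzero summands. The space
\[
 \Hom(P_jX_k,P^RZ)\cong\Hom(PP_jX_k,Z)
\]
is concentrated in degree $0$, by (1), (2) and \eqref{range}. Thus $n_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The vector $G(z)$ has top weight, so it is extremal. Let $\Phi\colon V(\mu)\to V^\circ(\lambda)$ be the homomorphism with $\Phi(u_\mu)=G(z)$. We prove (2) and (3) for $\Phi$, and then show that it kills $R(\mu)$.

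Write $G(z)=[M]$, where $M$ is of the form $P_cX_l$. Then $M$ is pure, and $\End(M)=\C$ by \eqref{range}. Let $v'_k\in V(\mu)$ be the vectors of \S\ref{ss:ext}. Let $A_k$ be as in \eqref{Ak} for the weight $\mu$, and put $M_k=A_kM$. By Lemma \ref{pure}, the objects $M_k$ and $PM_k$ ($P\in\cP$) are pure. Moreover,
\[
 \Phi(G(c)v'_k)=[P_cM_k].
\]

(2) Let $b\in\B(\mu)$ and write $\Phi(G(b))=\sum_{b'}n_{b'}G(b')$. The $n_{b'}$ are bar-invariant elements of $\Z[q^{\pm1}]$. The vector $\Phi(G(b))$ is the class of a pure object $Z$. By Propositions \ref{compare} and \ref{mixed}(2), its pairing with each $G(b')$ has no negative powers of $q$. Theorem \ref{thm1}(2) then shows that the $n_{b'}$ have none, so they are integers. Thus $n_{b'}$ is the constant term of that pairing. When $\sigma=1$, this is the multiplicity of a summand of $Z$.

(3) By (2), $\Phi$ induces a map $\Phi^0$ at $q=0$. It commutes with the Kashiwara operators and sends $u_\mu$ to $z$. If $b\in\B_0(\mu)$ is obtained from $u_\mu$ by a sequence of these operators, then $\Phi^0(b)$ is obtained from $z$ by the same sequence. It is nonzero, because the reverse sequence takes it back to $z$. Every element of the component of $z$ arises in this way. Since the coefficients in (2) are constants, $\Phi(G(b))=G(\Phi^0b)$.

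(1) Suppose that $\Phi(R(\mu))\ne0$. A nonzero submodule of $V^\circ(\lambda)$ is not orthogonal to $u_\lambda$, so it contains a nonzero vector of weight $\lambda$. By Theorem \ref{thm1}(1), there is thus a global base element $G(c)v'_k\in R(\mu)$ of weight $\lambda$ with nonzero image. Put $P=P_c$. Then $PM_k\ne0$.

Let $\cN$ be the quotient of $\cU1_\mu$ by the $2$-morphisms $\theta$ with $\theta M=0$, and let $Y$ be the image of $1_\mu$. The functor $\cN\to\cM$, $AY\mapsto AM$, is faithful. Hence $Y$ is full, and $\cN$ vanishes in weights with $D<0$, which implies \eqref{star}. By Proposition \ref{mixed}, for large $l$ we have
\[
 Y_k\cong q^{n_0}P_0Y_l,\qquad P^RPY_k\cong\bigoplus_{j\ge1}q^{n_j}P_jY_l ,
\]
with $P_j\in\cP$ and all $P_jY_l\ne0$.

Apply the functor to $\cM$. The objects $P_jM_l$ are nonzero and pure. The objects $M_k$ and $P^RPM_k$ are pure by Lemma \ref{pure}. Therefore all $n_j$ vanish, including $n_0$.

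The unit $Y_k\to P^RPY_k$ has degree $0$, and it is nonzero because $PY_k\ne0$. By Proposition \ref{mixed}(2), one of its components is an isomorphism. So $Y_k$ is a summand of $P^RPY_k$.

Since $Y_k$ is full, the inclusion and projection lift to degree zero $2$-morphisms $1\to P^RP\to1$ in $\cU$. Their composite is a nonzero scalar by (K1). Hence $1$ is a summand of $P^RP$ in $\cU$.

Now let $X'_k$ be the analogue of $X_k$ in $\cM(\mu)$. It is a summand of $P^RPX'_k$, so $PX'_k\ne0$. By the proof of Theorem \ref{thm1}, this contradicts $G(c)v'_k\in R(\mu)$.

Thus $\Phi$ descends to $\Phi_z$. A homomorphism $V^\circ(\mu)\to V^\circ(\lambda)$ is determined by the image of $u_\mu$, so the $\Phi_z$ form a basis.
\end{proof}

In particular, $\End(V^\circ(\lambda))$ has the basis $\{\Phi_z\mid\wt z=\lambda\}$, with structure constants in $\Z$. They lie in $\Z_{\ge0}$ if $\g$ is symmetric.

\section{Tensor product modules}

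In this section $\g$ is indecomposable of indefinite type. Let $Q^+_{\mathbb R}$ be the real cone spanned by the simple roots. By \cite[Theorem 4.3]{Kac}, there is $\beta_0\in Q^+_{\mathbb R}$ with $(\beta_0,\alpha_i)<0$ for all $i$. Hence no nonzero element of $Q^+_{\mathbb R}$ is orthogonal to all simple roots.

\begin{Lemma}\label{cone}
Suppose that neither $\lambda$ nor $-\lambda$ lies in the Tits cone. Then there is $\mu\in W\lambda$ such that $(\mu,\wt v_k)>(\lambda,\lambda)$ for infinitely many $k$.
\end{Lemma}

\begin{proof}
Write $\wt v_k=\lambda-\beta_k$. No element of $W\lambda$ is antidominant, so $\hgt\beta_k\to\infty$. Let $y\in Q^+_{\mathbb R}$ be a limit point of $\beta_k/\hgt\beta_k$. From $(\beta_k,\beta_k)=2(\beta_k,\lambda)$ we get $(y,y)=0$.

We claim that $Wy\subset Q^+_{\mathbb R}$. Let $u$ be extremal, and let $u'$ be whichever of $u$ and $S_{s_i}u$ has the higher weight. Then $\U^-u'$ contains $\U^-u$ and is stable under $e_i$ and $f_i$. So its set of weights is stable under $s_i$. By induction on the length of $w$, all the $w(\wt v_k)$ are weights of a single space $\U^-S_{w'}u_\lambda$. Thus $w'\lambda-w(\wt v_k)\in Q^+_{\mathbb R}$ for all $k$. Dividing by $\hgt\beta_k$ proves the claim.

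Exchanging the roles of $e_i$ and $f_i$, we obtain weights $\lambda+\gamma_k\in W\lambda$ with $\hgt\gamma_k\to\infty$. A limit point $x$ of $\gamma_k/\hgt\gamma_k$ satisfies $(x,x)=0$ and $Wx\subset Q^+_{\mathbb R}$.

Next, any $v$ with $Wv\subset Q^+_{\mathbb R}$ satisfies $(v,v)\le0$. Indeed, choose $v'\in Wv$ whose height is within $\epsilon$ of the infimum. Then $\langle h_i,v'\rangle\le\epsilon$ for all $i$. So
\[
 (v,v)=(v',v')\le\epsilon\,(\max_id_i)(\hgt v+\epsilon),
\]
and we let $\epsilon\to0$. Taking $v=wx+y$ gives $(wx,y)\le0$ for all $w\in W$.

Suppose that the lemma fails. Dividing by $\hgt\beta_k$ gives $(\mu,y)\ge0$ for all $\mu\in W\lambda$. Taking $\mu=w(\lambda+\gamma_k)$ and passing to the limit gives $(wx,y)\ge0$. So $y$ is orthogonal to $Wx$.

But $(x,\alpha_i)\ne0$ for some $i$, so the span of $Wx$ contains $\alpha_i$. By indecomposability it contains every simple root. This is a contradiction, since $y$ is a nonzero element of $Q^+_{\mathbb R}$.
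\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Under (1), the modules are irreducible highest or lowest weight modules, and (2) and (3) hold by \cite{K91}.

Suppose that (1) fails, and take $\mu=w\lambda$ as in Lemma \ref{cone}. By Lemma \ref{chain}, we can choose $k$ with $(\mu,\wt v_k)>(\lambda,\lambda)$ and $S_wu_\lambda=G(c)v_k$ for some $c$. Conditions (2) and (3) depend only on the orbit $W\lambda$, so we may replace $\lambda$ by $\wt v_k$.

Then $G(c)u_\lambda$ is a global base element of weight $\mu=\lambda+\beta$, where
\[
 n:=(\lambda,\beta)>0,\qquad(\beta,\beta)=-2n .
\]
The image of $G(c)u_{m\lambda}$ in $V(\lambda)^{\otimes m}$ has the component
\[
 q^{-(m-1)n}\,G(c)u_\lambda\otimes u_\lambda^{\otimes(m-1)}
\]
in $V(\lambda)_\mu\otimes V(\lambda)_\lambda^{\otimes(m-1)}$. So $G(c)u_{m\lambda}$ is nonzero, and hence is a global base element. Its image is not in $\La(\lambda)^{\otimes m}$. Thus (3) fails.

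Moreover,
\[
 (m\lambda+\beta,m\lambda+\beta)-(m\lambda,m\lambda)=2(m-1)n>0 .
\]
By Theorem \ref{thm1}(2), $G(c)u_{m\lambda}$ lies in $R(m\lambda)$. Thus (2) fails.
\end{proof}

\begin{Remark}
Here is an explicit counterexample to Kashiwara's conjecture. Take the Cartan matrix $\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$ and $\lambda=\Lambda_1-2\Lambda_2$. Then $f_2f_1u_\lambda=S_{s_2s_1}u_\lambda\ne0$. The image of $f_2f_1u_{2\lambda}$ in $V(\lambda)^{\otimes2}$ contains the term $q^{-1}u_\lambda\otimes f_2f_1u_\lambda$, so $f_2f_1u_{2\lambda}\ne0$. Its weight has squared length $(2\lambda,2\lambda)+2$. It is therefore a global base element in $R(2\lambda)$.
\end{Remark}

\begin{Remark}
Our arguments do not describe $\B^\circ(\lambda)$ combinatorially, and the vanishing of $R(\lambda)$ in affine type is quoted from \cite{N,BN}, not reproved. We also do not claim that every component of $\B^\circ(\lambda)$ contains an element of top weight, as it does in affine type. We do not know whether $R(\lambda)$ is generated by the weight spaces with $D(\xi)<0$.
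\end{Remark}

\end{document}
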